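# The classification of two-dimensional Markovian holonomy fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every stochastically continuous Markovian holonomy field is given by the Driver–Sengupta formula, and is therefore determined by its Lévy process. This holds for all compact Lie groups, all compact surfaces and all constraints. It answers a question of Lévy and proves a conjecture of Gabriel. We then drop the Markov property. On the one-ended surface of infinite genus and area, every stochastically continuous gauge field invariant under area-preserving diffeomorphisms is a unique mixture of Yang–Mills fields, each built from a closed subgroup and a Lévy process on it. Finally, we classify the regular, non-degenerate oriented fields that satisfy all the axioms except normalisation.

## 1. Introduction

### 1.1. Previous results

Lévy [L] defined Markovian holonomy fields in order to axiomatise two-dimensional Yang–Mills theory. He showed that a regular field determines a Lévy process, which in turn determines its partition functions [L, Prop. 4.2.1]. For every admissible Lévy process he constructed a regular field, now called its *Yang–Mills field* [L, Thm 4.3.1]. He left open whether the Lévy process determines the field.

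Gabriel [G] classified the analogous fields on the plane, under an independence axiom, by means of a de Finetti theorem for braid groups. He deduced that a regular oriented field agrees with a Yang–Mills field on the loops in a genus-zero part of a surface. He conjectured that the two fields always coincide [G, §11.6].

To my knowledge this is the best previous result. Runkel and Szegedy [RS] classify area-dependent field theories at the level of amplitudes, which does not address the law of the holonomies. Lemoine and Nohra [LN] obtain the fields that Lévy constructed as scaling limits of lattice models.

### 1.2. Definitions

Let $G$ be a compact Lie group, possibly disconnected or finite, with Haar probability $dx$ and a bi-invariant distance $d$. *Central* means invariant under conjugation. For an irreducible unitary representation $\pi$ with character $\chi_\pi$ and a measure $\eta$, put $\pi(\eta)=\int\pi\,d\eta$. The norm $\|\cdot\|$ on matrices is the Hilbert–Schmidt norm.

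Surfaces carry a smooth positive area density, and $|A|$ denotes area. Paths are rectifiable. We write $c_k\to c$ if the paths converge uniformly, in suitable parametrisations, and their lengths converge.

A *holonomy* is a map $h$ from paths to $G$ with $h(c^{-1})=h(c)^{-1}$ and $h(cc')=h(c')h(c)$. A $G$-valued function $j$ on the surface acts by the gauge transformation $h(c)\mapsto j(c(1))^{-1}h(c)j(c(0))$. All measures on holonomies are finite, positive, gauge-invariant and defined on the cylinder σ-field. Such measures correspond bijectively to the measures on the gauge-invariant σ-field used in [L]; see [G, §1.2].

A measure is *stochastically continuous* if $h(c_k)\to h(c)$ in measure whenever $c_k\to c$ with fixed endpoints. When loops converge with moving base points, we tacitly conjugate them by short arcs.

A *datum* $X$ consists of a compact surface $M$, finitely many disjoint smooth circles in its interior (*marks*), and a conjugacy class (*constraint*) for each mark and each boundary circle. Reversing a circle inverts its class. A *Markovian holonomy field* assigns to each datum a measure $\mathsf{HF}_X$ on holonomies, subject to the following axioms.

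- **A1.** The constraints hold almost everywhere.
- **A2.** $\mathsf{HF}_X$ depends measurably on the constraints.
- **A3.** Integrating the constraint $[x]$ of a mark against $dx$ erases the mark.
- **A4.** The family is invariant under area-preserving diffeomorphisms of data.
- **A5.** Disjoint unions give product measures.
- **A6.** If $M$ is cut along a mark, the pull-back of $\mathsf{HF}_X$ agrees on gauge-invariant events with the measure of the cut datum. The new boundary inherits the constraint, which is squared if the mark is one-sided.
- **A7.** If $M$ is connected and unmarked, integrating the total mass against $dx$ in the constraint of any one boundary circle gives $1$.

In an *oriented* field, surfaces are oriented and diffeomorphisms preserve orientation. Both [L] and [G] impose A4 for larger classes of homeomorphisms, so our results apply to their fields.

The total masses are the *partition functions*. For connected unmarked data they depend only on the topological type, the area and the constraints [L, Prop. 4.1.1]. Let $Q_t(x)$ be the partition function of a disc of area $t$ with constraint $[x]$. For an unoriented field, $Q_t(x)=Q_t(x^{-1})$. A field is *non-degenerate* if its partition functions are strictly positive. It is *regular* if it is stochastically continuous and its partition functions are continuous in area and constraints.

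A *graph* on $X$ is a finite embedded graph that contains the marks and the boundary and whose faces are open discs. It is *tame* if its edges are smooth and, in some chart at each vertex, they are distinct rays. Choose a metric for which the marks and the boundary are geodesic. Piecewise geodesic paths are dense, and any finitely many of them lie in a piecewise geodesic graph, which is tame after subdivision [L, Props 1.2.12, 1.4.8]. Hence *a stochastically continuous measure is determined by its restrictions to tame graphs*.

The *uniform measure* $\mathsf U_X^\Gamma$ on a graph $\Gamma$ is a product measure. Each edge outside the marks and the boundary carries Haar measure. The edges of each constrained circle carry the unique gauge-invariant probability that satisfies the constraint.

### 1.3. Results

**Theorem A.** *Let $\mathsf{HF}$ be a stochastically continuous Markovian holonomy field, oriented or not. The measures $Q_t\,dx$ are the marginals of a conjugation-invariant Lévy process. For every datum $X$ and every tame graph $\Gamma$ on it,*
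$$\mathsf{HF}_X\big|_\Gamma(dh)=\prod_{F\text{ face}}Q_{|F|}\big(h(\partial F)\big)\;\mathsf U_X^\Gamma(dh).\tag{1}$$
*The field is determined by its Lévy process.*

Formula (1) is the Driver–Sengupta formula. The theorem assumes neither continuity nor positivity of the partition functions.

A Lévy process is *admissible* if its marginals have strictly positive, continuous, central densities. In the unoriented case these must also be invariant under inversion. Theorem A and Lévy's existence theorem give Gabriel's conjecture.

**Corollary.** *Every regular non-degenerate Markovian holonomy field is the Yang–Mills field of its Lévy process. Such fields are thus in bijection with admissible Lévy processes.*

In particular, the usual Yang–Mills measure has an axiomatic characterisation. Let $G$ be connected with simple Lie algebra, and suppose in Theorem A that $\int_{d(1,x)>\varepsilon}Q_t\,dx=o(t)$ for every $\varepsilon>0$. By Hunt's theorem [H], the generator of the Lévy process is a bi-invariant differential operator of order at most two, hence a multiple of the Laplacian. So the field is the heat-kernel Yang–Mills measure for some coupling constant.

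The second theorem assumes no Markov or independence property. Let $S$ be an oriented surface without boundary, of infinite genus, with one end, and with an area form $\omega$ of infinite total area. It is an increasing union of compact connected surfaces $S_n\subset\operatorname{int}S_{n+1}$, each with one boundary circle. An *invariant field* is a stochastically continuous, gauge-invariant probability on holonomies on $S$ that is invariant under compactly supported area-preserving diffeomorphisms.

A *filled graph* is a finite connected tame graph in $S$ whose bounded faces are discs. A *lasso basis* of $\pi_1(\Gamma)$ is a free basis that contains a conjugate of $\partial F$ for each bounded face $F$. Such bases exist, as shown in §4.1.

A *pair* $(H,\nu)$ consists of a closed subgroup $H\subset G$ and a weakly continuous convolution semigroup $(\nu_t)_{t\ge0}$ of $H$-central probabilities on $H$, with $\nu_0=\delta_1$. Let $\lambda_H$ be the Haar probability of $H$. Give the elements of a lasso basis independent holonomies, with law $\nu_{|F|}$ for the lasso around $F$ and law $\lambda_H$ for the other elements. Then apply a uniform $G$-valued gauge transformation. Call the resulting law $\mathsf{YM}^{H,\nu}_\Gamma$. It does not depend on the basis (§4.3).

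**Theorem B.** *For every invariant field $P$ there is a random pair $(H,\nu)$ such that*
$$P\big|_\Gamma=\mathbb E\big[\mathsf{YM}^{H,\nu}_\Gamma\big]\quad\text{for every filled graph }\Gamma .$$
*The law of $(H,\nu)$ can be taken invariant under conjugation by $G$, and it is then unique. Conversely, every random pair defines an invariant field.*

Together, the two theorems show that A7 only removes local factors.

**Theorem C.** *Let $\mathsf{HF}$ be an oriented, regular, non-degenerate family satisfying A1–A6. Then there are a Yang–Mills field $\mathsf{YM}$, reals $a,b$, and a continuous central function $\psi>0$ with $\psi(x)\psi(x^{-1})=1$, such that*
$$\mathsf{HF}_X=e^{a|M|+b\chi(M)}\prod_i\psi(x_i)\;\mathsf{YM}_X .$$
*Here $\chi(M)$ is the Euler characteristic and the $[x_i]$ are the constraints on the positively oriented boundary circles.*

### 1.4. Method

The difficulty is that A6 forgets how the two sides of a cut are glued, so it says nothing directly about loops that cross the cut. We instead replace an edge by $n$ parallel copies separated by holes. By symmetry, each copy has the same joint law with the rest of the graph as the original edge. By A7, the copies are orthogonal. Averaging over them shows that the edge is Haar distributed and independent of the other edges. The results of [G] on genus zero are not needed.

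Averaging over diffeomorphic copies is familiar from uniqueness theorems in loop quantum gravity, such as [LOST]. The use of de Finetti's and Jordan's theorems in the present subject is due to Gabriel. An abelian analogue of the way Haar measures arise in Theorem B appears in [BGK, Thm 4.1].

## 2. Free boundary conditions

In §§2–3, $\mathsf{HF}$ is as in Theorem A. We allow some boundary circles of a datum to be *free*, which means that their constraints are integrated against $dx$.

The *pieces* of a datum are the components obtained by cutting along all its marks. A datum is *open* if every piece has a free circle. By A5–A7, the measure of an open datum is a probability, which we denote by $\mathbb P_X$. It is stochastically continuous by dominated convergence.

Suppose that disjoint smooth interior circles $c_1,\dots,c_k$, disjoint from the marks, form the common frontier of two subsurfaces with $M=N\cup N'$. Regard $N$ as a datum in which the $c_i$ are free. Let $Z_{N'}(x_1,\dots,x_k)$ be the mass of $N'$ when each $c_i$ is constrained to $[x_i]$. Applying A3, A6, A5 and A1 in turn, we get
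$$\mathsf{HF}_X(\Phi)=\mathsf{HF}_N\Big(\Phi\cdot Z_{N'}\big(h(c_1),\dots,h(c_k)\big)\Big)\tag{2}$$
for every $\Phi\ge0$ that depends only on paths in $N$. The axioms give this for gauge-invariant $\Phi$. It extends to all $\Phi$ because both sides are gauge-invariant measures on $N$.

**Lemma 1.** *Let $X$ be open.*

*(a) If $N'$ has no marks and each of its components contains a free circle of $X$, then the restriction of $\mathbb P_X$ to $N$ is $\mathbb P_N$.*

*(b) If $X$ remains open when some circles are added as marks, then under $\mathbb P_X$ their holonomies are Haar distributed and have independent conjugacy classes.*

*Proof.* In (a), A5 and A7 give $Z_{N'}=1$ in (2). In (b), the marked datum has mass $1$ for all values of the new constraints. So A3 and A1 give the law of the classes, and gauge invariance gives the law of each holonomy. ∎

We also use the following fact, which follows by approximating $f$ in $L^1(G)$ by continuous functions.

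**(∗)** *If Haar distributed variables $g_k$ converge in probability to $g$, then $g$ is Haar distributed, and $f(g_k)\to f(g)$ in $L^1$ for every $f\in L^1(G)$.*

**Lemma 2.** *The map $t\mapsto Q_t$ is continuous from $(0,\infty)$ to $L^1(G)$, and $Q_t\,dx\to\delta_1$ as $t\to0$.*

*Proof.* Let $K_s(x,y)$ be the partition function of an annulus of area $s$ whose two circles are oriented in parallel. By A7 it integrates to $1$ in each variable. By (2), $Q_{t+s}(y)=\int Q_t(x)K_s(x,y)\,dx$.

In an annulus with two free circles, take parallel interior circles $c$ and $c_s$ that enclose area $s$ between them, with $c_s\to c$ as $s\to0$. By Lemma 1(a), the classes of their holonomies have joint density $K_s$. Therefore
$$\|Q_{t+s}-Q_t\|_{L^1}\le \mathbb E\,\big|Q_t(h(c))-Q_t(h(c_s))\big|,$$
and this tends to $0$ with $s$ by (∗). The kernels $K_s$ are contractions of $L^1$, so the left side is non-increasing in $t$. This gives uniform continuity on each $[t,\infty)$.

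In a disc with free boundary, (2) and A7 show that the holonomy of a circle enclosing area $t$ has law $Q_t\,dx$. Shrinking the circle to a point proves the second claim. ∎

## 3. Proof of Theorem A

Fix a datum $X$ and a tame graph $\Gamma$ on it. Exhaust each face $F$ by smooth closed discs $D_F^0,D_F^1,\dots$, each in the interior of the next, whose boundaries satisfy $c_F^k\to\partial F$. Such discs are obtained by pushing the boundary walk of $F$ slightly inwards and rounding its corners. Put
$$N_k=M\setminus\bigcup_F\operatorname{int}D_F^k .$$
Give $N_k$ the marks and constraints of $X$, and let the circles $c_F^k$ be free. Each $N_k$ is an open datum, and $\bigcap_kN_k=\Gamma$. Write $\mathbb P=\mathbb P_{N_0}$. By Lemma 1(a), $\mathbb P$ restricts to $\mathbb P_{N_k}$ on $N_k$.

**Proposition 3.** *The restriction of $\mathbb P$ to $\Gamma$ is $\mathsf U_X^\Gamma$.*

*Proof.* Let $e$ be an edge outside the marks and the boundary.

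*Parallel copies.* Near an interior point of $e$, choose coordinates $(u,v)\in R=(-3\delta,3\delta)^2$ in which the area is $du\,dv$ and $\Gamma\cap R=\{v=0\}$. To find them, straighten $e$ and then replace $v$ by the integral of the area density in the $v$ direction. We may assume $R\subset\operatorname{int}N_0$.

Let $\varphi$ be smooth, with $0<\varphi<\delta$ on $(-\delta,\delta)$ and $\varphi=0$ elsewhere. Let $\zeta$ be a smooth function supported in $(-3\delta,3\delta)$ and equal to $1$ on $[-2\delta,2\delta]$. Let $\theta_s$ be the flow of $\varphi(u)\zeta(v)\partial_v$. For $0\le s\le1$ and $|v|\le\delta$,
$$\theta_s(u,v)=(u,\,v+s\varphi(u)).$$
So $\theta_s$ preserves area near $\Gamma$. It fixes every edge other than $e$.

Fix $n$, and put $e_j=\theta_{j/n}(e)$ for $1\le j\le n$. Consecutive copies bound a lens inside $R$. Remove from $N_0$ a small disc in the interior of each of these $n-1$ lenses, and declare the new circles free. Call this open datum $N^*$, and its law $\mathbb P^*$.

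*Each copy can replace $e$.* Fix $j$. For large $k$, the map $\theta_{j/n}$ preserves area on $N_k$, and $\theta_{j/n}(N_k)$ avoids the new holes. Each component of its complement in $N^*$ is an annulus, possibly with holes, that has no marks and contains a free circle $c_F^0$. By Lemma 1(a) and A4, for every bounded function $\Phi$ of the holonomies of the other edges,
$$\mathbb E\big[\Phi\,\pi(h(e))\big]=\mathbb E^*\big[\Phi\,\pi(h(e_j))\big].\tag{3}$$

*The copies are orthogonal.* For $i<j$, the element $h(e_i)^{-1}h(e_j)$ is conjugate to the holonomy around the lens between $e_i$ and $e_j$. Rounding the two tips of this lens gives smooth circles that converge to its boundary.

Adding such a circle as a mark leaves $N^*$ open. Indeed, its inside contains a new hole, and the rest of its piece is connected and contains an old hole. By Lemma 1(b) and (∗), for non-trivial $\pi$ and $i\ne j$,
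$$\mathbb E^*\chi_\pi\big(h(e_i)^{-1}h(e_j)\big)=0 .$$
Expanding the square, we obtain
$$\mathbb E^*\Big\|\frac1n\sum_{j=1}^n\pi(h(e_j))\Big\|^2=\frac{\dim\pi}{n}.$$

*Conclusion.* Averaging (3) over $j$ gives
$$\big\|\mathbb E[\Phi\,\pi(h(e))]\big\|\le\sup|\Phi|\,\sqrt{\dim\pi/n}.$$
The left side does not depend on $n$, so it vanishes. By the Peter–Weyl theorem, $h(e)$ is Haar distributed and independent of the family of all other edges.

This applies to every unconstrained edge. The remaining edges form disjoint circles. Their joint law is gauge-invariant, and by A1 it is carried by a single gauge orbit. It is therefore the unique invariant probability on that orbit. ∎

*Proof of Theorem A.* First suppose that every piece of $X$ contains at least two faces. Put
$$W_k=\prod_FQ_{|D_F^k|}\big(h(c_F^k)\big),$$
and let $\mathcal F_k$ be the σ-field generated by the paths in $N_k$. By (2),
$$\mathsf{HF}_X(\Phi)=\mathbb E[\Phi W_k]\quad\text{for all $\mathcal F_k$-measurable }\Phi\ge0.\tag{4}$$
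In particular $W_0$ is integrable and $W_k=\mathbb E[W_0\mid\mathcal F_k]$. So the sequence $(W_k)$ is uniformly integrable.

For $k\ge1$, adding $c_F^k$ as a mark leaves $N_0$ open: one side contains $c_F^0$, and the other contains the hole of another face. Thus $h(c_F^k)$ is Haar distributed under $\mathbb P$. It converges in probability to $h(\partial F)$. By Lemma 2 and (∗), the factor of $W_k$ indexed by $F$ converges in $L^1$ to $Q_{|F|}(h(\partial F))$.

Hence $W_k\to\prod_FQ_{|F|}(h(\partial F))$ in probability, and by uniform integrability also in $L^1$. Take $\Phi$ in (4) to be a bounded function of the edge holonomies, let $k\to\infty$, and apply Proposition 3. This proves (1) for such graphs, for every value of the constraints.

Apply this to a disc divided in two by an arc. Taking total masses gives
$$Q_{s+t}(x)=(Q_s*Q_t)(x)\quad\text{for every }x\in G.\tag{5}$$
By (5), A7 and Lemma 2, the measures $Q_t\,dx$ are the marginals of a conjugation-invariant Lévy process.

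For a general tame graph, divide each face in two by a new edge and apply the case already proved. Integrating out the new edges with (5) gives (1).

Finally, $Q_t=Q_{t/2}*Q_{t/2}$ everywhere, so the Lévy process determines $Q_t$ at every point. By (1) it determines the field on all tame graphs, and hence the whole field. ∎

## 4. Proof of Theorem B

Fix an invariant field $P$.

### 4.1. Combs

A *comb* consists of an oriented smooth embedded arc $I\subset S$ and finitely many disjoint smooth embedded arcs, called *teeth*. Each tooth meets $I$ only at its two endpoints, its *feet*. It meets $I$ there transversally, from the left, and at interior points of $I$.

The *loop* of a tooth starts at the origin of $I$, follows $I$ to the second foot, follows the tooth to the first foot, and returns along $I$. A tooth is a *petal* if, together with the segment between its feet, it bounds a disc on the left of $I$ whose interior misses the comb. The other teeth are *chords*. We require that the complement of the comb and its petal discs be connected.

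The *type* $w$ of a comb records the order and pairing of the feet, which teeth are petals, and the areas of the petal discs. The two feet of a petal are consecutive. Deleting a tooth leaves a comb.

Every such type occurs in $S$. To see this, thicken the abstract comb with its petal discs. Glue a connected surface along the whole boundary, leaving one new boundary circle, and embed the result in $S$. Since $S$ has infinite area, the petal areas can then be adjusted at will.

**Lemma 4.** *The joint law $P_w$ of the holonomies of the loops of a comb depends only on its type $w$. It is weakly continuous in the petal areas.*

*Proof.* Take two combs of the same type. Together with their petal discs, they have regular neighbourhoods that are diffeomorphic by a map matching the combs. In a large $S_n$, the complements of these neighbourhoods are connected, and they have the same Euler characteristic and the same number of boundary circles. By the classification of surfaces, a compactly supported diffeomorphism $\phi$ takes the first comb to the second. We correct $\phi$ by Moser's method [M].

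Write $\phi^*\omega-\omega=d\beta$ with $\beta$ compactly supported. By Stokes' theorem, $\beta$ has zero period on each petal loop of the first comb. By connectedness of the complement, each chord is crossed once by a closed curve that misses the rest of the comb. Adding to $\beta$ multiples of closed forms dual to these curves, we make all its periods on the comb vanish.

Then $\beta$ has a primitive along the comb. By transversality, this primitive extends to a smooth compactly supported function on $S$. After subtracting its differential, $\beta$ pulls back to zero on $I$ and on each tooth.

Define $V_s$ by $\iota_{V_s}(\omega+s\,d\beta)=-\beta$ for $0\le s\le1$. This vector field is tangent to $I$ and to the teeth, and it vanishes at the feet. Its time-one flow $\theta$ satisfies $(\phi\theta)^*\omega=\omega$. The map $\phi\theta$ takes the first comb to the second, except possibly for the two end segments of $I$. Changing these segments conjugates all the holonomies simultaneously, which does not affect their law. This proves the first claim.

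All nearby petal areas are realised by $C^1$-small changes of the teeth. So the second claim follows from stochastic continuity. ∎

The next lemma allows us to compute with homotopy classes.

**Lemma 5.** *Let $U$ be a sufficiently thin regular neighbourhood of a filled graph $\Gamma$. Consider a comb drawn in $U$. Say that a petal encloses a bounded face $F$ if its disc contains $F\setminus U$, and assume that every petal encloses some face. Represent the loops of the comb by homotopic loops in $\Gamma$. Their holonomies have law $P_w$, where $w$ is the type of the comb with each petal area replaced by the total area of the faces it encloses.*

*Proof.* After an isotopy of $U$, we may assume that the comb starts at a vertex.

Define a smooth map $r:S\to S$ in two steps. First, in tubular coordinates, squeeze a thin band along each edge transversally onto the edge, switching the squeezing off inside small discs around the vertices. Second, in the charts where the edges are rays, squeeze these discs radially onto the vertices. Each step can be taken non-decreasing along the squeezed segments and equal to the identity away from $\Gamma$. For thin $U$, the map $r$ sends $U$ onto $\Gamma$ and is a homotopy inverse of the inclusion.

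In the same coordinates, replace each step by $(1-\varepsilon)\,\text{step}+\varepsilon\,\mathrm{id}$. This gives diffeomorphisms $r_\varepsilon$ that preserve every vertex, edge and face and converge to $r$ in $C^1$.

The image of the comb under $r_\varepsilon$ is a comb with the same pattern of feet. Since $r_\varepsilon(U)$ shrinks to $\Gamma$, its petal areas converge to those of $w$. Each of its loops $r_\varepsilon(\gamma)$ converges to $r(\gamma)$. By Lemma 4 and stochastic continuity, the holonomies of the loops $r(\gamma)$ have law $P_w$.

Finally, $r(\gamma)$ is a limit of homotopic loops in $\Gamma$ with finitely many turning points, obtained by replacing short subpaths by shortest paths in $\Gamma$. By multiplicativity, each of these has the holonomy of the corresponding reduced edge loop. So $r(\gamma)$ has that holonomy almost surely. ∎

Let $K$ be the union of $U$ and the bounded faces of $\Gamma$. It is a disc with bands attached, and its complement is connected. Draw a comb in $K$ with one chord along each band and one petal for each bounded face. By an isotopy of $K$, arrange that each petal encloses its own face. Then $U$ deformation retracts onto the comb, so the loops of the comb form a lasso basis.

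By Lemma 5, the representation in Theorem B therefore reduces to finding one random pair such that, for all types $w$,
$$P_w=\mathbb E\Big[\bigotimes_{\text{chords}}\lambda_H\otimes\bigotimes_{\text{petals }y}\nu_{\operatorname{area}(y)}\Big].\tag{6}$$

From now on we use the same letter for a tooth and for the holonomy of its loop. Let $\mu$ be the law of a single chord. A comb is itself a filled graph, so Lemma 5 applies to other combs drawn in its neighbourhood $U$. This gives three rules.

**(R1)** *The following have law $\mu$:*

- *$xx'$ and $xx'^{-1}$, when the chords $x,x'$ cross, that is, when their feet alternate;*
- *$x_1\cdots x_k$, when these chords lie side by side in this order;*
- *$xy$, when a petal $y$ follows a chord $x$.*

Delete all other teeth. In the first case $U$ is a one-holed torus, and both classes contain non-separating simple curves. In the other two cases the product is the outer boundary circle of $U$. That circle does not separate $S$, because $K$ has another boundary circle and connected complement. Every non-separating simple curve is isotopic to the loop of a comb with one chord, so Lemma 5 applies.

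**(R2)** *Replacing adjacent petals $y,y'$ of areas $s,t$ by the product $yy'$ gives the law of the type in which they are merged into one petal of area $s+t$.*

For this, draw one tooth around both petals.

**(R3)** *If a petal $y$, a chord $x$ and a petal $y'$ lie side by side in this order, then $(y,\,xy'x^{-1})$ has the law of $(y,y')$.*

For this, reroute $I$ along the tooth $x$. The result is a comb with two petals.

### 4.2. Proof of (6)

Place one copy of every finite type in a row, in any linear order. For each two non-crossing chords, add a chord that crosses both. Call the resulting teeth *primary*.

Now replace each primary tooth $z$ by copies $z_1,z_2,\dots$. A petal is replaced by consecutive petals of the same area. For a chord, each foot is replaced by consecutive feet in the order $1,2,\dots$, so that the copies cross pairwise. Every finite subfamily is a type, and the laws $P_w$ are consistent under deletion. By Kolmogorov's theorem, all these variables can be defined on one probability space.

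For real $f\in C(G)$, the expectation $\mathbb E f(z_i)f(z_j)$ takes one value for $i=j$ and one value for $i\neq j$. So the averages $n^{-1}\sum_{j\le n}f(z_j)$ form a Cauchy sequence in $L^2$. Since $C(G)$ is separable, their limits are the integrals of $f$ against a random probability $\eta_z$.

Take finitely many primary teeth forming a type $w$. Any choice of one copy of each also has type $w$. Averaging over these choices gives
$$P_w=\mathbb E\Big[\bigotimes_{z\in w}\eta_z\Big].\tag{7}$$

We identify the $\eta_z$ by computing second moments. Fix $\pi$, and put $A_z=\pi(\eta_z)$ and $c=\operatorname{Re}\int\chi_\pi\,d\mu$. By the definition of $\eta_z$,
$$\mathbb E\|A_z\|^2=\operatorname{Re}\mathbb E\,\chi_\pi(z_1z_2^{-1}).\tag{8}$$

**Step 1: chords.** Let $x,x'$ be crossing primary chords. By (R1), (7) and (8),
$$\mathbb E\|A_x\|^2=\mathbb E\|A_{x'}\|^2=\operatorname{Re}\mathbb E\operatorname{Tr}A_xA_{x'}^*=\operatorname{Re}\mathbb E\operatorname{Tr}A_xA_{x'}=c.$$
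Hence $A_x=A_{x'}=A_{x'}^*$ almost surely. Any two primary chords are joined by a chain of crossings. So they all have the same measure $\eta$, and $A=\pi(\eta)$ is Hermitian.

By (R1), $\mathbb E\operatorname{Tr}A^k=c$ for all $k\ge1$. Therefore
$$\mathbb E\|A^2-A\|^2=c-2c+c=0.$$
This holds for every $\pi$, so $\eta*\eta=\eta$. An idempotent probability on a compact group is the Haar measure of a closed subgroup [KI]. Thus $\eta=\lambda_H$ for a random closed subgroup $H$, and $A$ is the orthogonal projection onto the $H$-fixed vectors.

**Step 2: petals.** For two petals $y,y'$ of area $t$, put $\rho(t)=\operatorname{Re}\mathbb E\chi_\pi(yy'^{-1})$. If they are primary, (7) and (8) give
$$\mathbb E\|A_y\|^2=\mathbb E\|A_{y'}\|^2=\operatorname{Re}\mathbb E\operatorname{Tr}A_yA_{y'}^*=\rho(t).$$
So $\eta_y=\eta_{y'}$ almost surely. Call this measure $\nu_t$, and put $B_t=\pi(\nu_t)$.

Apply (R2) to petals of areas $(s,t,s,t)$, and to petals of areas $(s,t,s+t)$. This gives
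$$\mathbb E\|B_sB_t\|^2=\operatorname{Re}\mathbb E\operatorname{Tr}B_sB_tB_{s+t}^*=\rho(s+t)=\mathbb E\|B_{s+t}\|^2 .$$
Thus $\nu_s*\nu_t=\nu_{s+t}$ almost surely.

**Step 3: $\nu_t$ is carried by $H$.** By (R1), $\operatorname{Re}\mathbb E\operatorname{Tr}AB_t=c=\mathbb E\operatorname{Tr}A$. For a unit vector $v$ we have $\operatorname{Re}\langle\pi(g)v,v\rangle\le1$, with equality only if $\pi(g)v=v$. So, almost surely, $\nu_t$-almost every $g$ fixes every $H$-fixed vector of every $\pi$. By the Peter–Weyl theorem for $G/H$, such a $g$ belongs to $H$.

**Step 4: $\nu_t$ is $H$-central.** By (R3) and (7),
$$\operatorname{Re}\mathbb E\int\operatorname{Tr}\big(B_t\pi(g)B_t^*\pi(g)^{-1}\big)\,\lambda_H(dg)=\rho(t).$$
Hence $\mathbb E\int\|B_t-\pi(g)B_t\pi(g)^{-1}\|^2\,\lambda_H(dg)=0$, which proves the claim.

**Step 5: continuity.** Put $\nu_0=\delta_1$. The measure $\mathbb E\nu_t$ is the law of a petal of area $t$, so it tends to $\delta_1$ as $t\to0$ by stochastic continuity. Thus $\mathbb E\|B_t-\mathrm{Id}\|\to0$. By the semigroup law, $t\mapsto B_t$ is continuous in $L^1$.

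The $L^1$-valued integrals $J_m=m\int_0^{1/m}B_s\,ds$ tend to the identity in $L^1$. So almost surely some $J_m$ is invertible. Since $B_tJ_m=m\int_t^{t+1/m}B_s\,ds$, we have almost surely
$$\|(B_t-B_{t'})J_m\|\le2m\sqrt{\dim\pi}\;|t-t'|\quad\text{for all rational }t,t'\ge0 .$$
Hence $(\nu_t)_{t\in\mathbb Q_+}$ extends almost surely to a weakly continuous semigroup of $H$-central probabilities on $H$. By continuity in $L^1$, the extension agrees almost surely with $\nu_t$ at each real $t$.

So $(H,\nu)$ is a random pair, and (7) becomes (6).

### 4.3. Uniqueness and the converse

Conjugating $(H,\nu)$ by an independent Haar element makes its law conjugation-invariant and preserves (6). Conversely, any representing pair with conjugation-invariant law satisfies (6). That formula gives all joint moments of the variables $\lambda_H(f)$ and $\nu_t(f)$ for $f\in C(G)$. These moments determine the law of the pair.

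It remains to check that each pair defines an invariant field. This follows the construction in [L].

Suppose first that $\nu_t=q_t\lambda_H$ for all $t>0$. Under independent Haar edge variables, the holonomies of any basis of $\pi_1(\Gamma)$ are independent and Haar distributed. This is clear for the basis given by a spanning tree, and it is preserved by Nielsen moves. Hence $\mathsf{YM}_\Gamma^{H,\nu}$ is the $G$-gauge average of
$$\prod_{F\text{ bounded}}q_{|F|}(h(\partial F))\prod_e\lambda_H(dh(e)).$$

This expression involves no basis. It is also consistent under refinement of filled graphs. Indeed, integrating out an edge between two bounded faces convolves their factors. Integrating out an edge between a bounded face and the unbounded face removes one factor.

For general $\nu$, convolve $\nu_t$ with the heat kernel of the identity component of $H$ at time $\varepsilon t$, and let $\varepsilon\to0$. Independence of the basis and consistency both pass to the limit.

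We thus obtain a probability on holonomies of piecewise geodesic paths. A Lévy process on a compact Lie group satisfies $\int d(1,x)\,\nu_t(dx)\le C\sqrt t$ [L, §4.3]. So $\mathbb E\,d(1,h(\partial D))\le C\sqrt{|D|}$ for piecewise geodesic discs $D$. Under this bound, [L, Thm 3.3.1] gives a unique stochastically continuous extension to all paths in each $S_n$.

Every graph is a limit of homeomorphic piecewise geodesic graphs with converging face areas [L, Prop. 1.4.10]. So the extension restricts to $\mathsf{YM}^{H,\nu}_\Gamma$ on every filled graph. These laws are preserved by compactly supported area-preserving diffeomorphisms, so the extension is an invariant field. Mixtures are invariant fields by dominated convergence. ∎

## 5. Proof of Theorem C

Let $Z_{g,p,t}(x_1,\dots,x_p)$ be the partition function of the connected surface of genus $g$ and area $t$ with $p$ positively oriented boundary circles. It is continuous, strictly positive and symmetric.

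**Step 1: normalising.** On continuous central functions, put
$$T_sf(x)=\int Z_{0,2,s}(x,y^{-1})f(y)\,dy.$$
Gluing gives $T_sT_t=T_{s+t}$. By the Perron–Frobenius theorem for strictly positive continuous kernels, $T_1$ has an eigenfunction $\psi>0$ whose eigenspace is one-dimensional. By commutation and continuity in $s$, we have $T_s\psi=e^{as}\psi$ for some real $a$. Scale $\psi$ so that $m(x)=\psi(x)\psi(x^{-1})$ has integral $1$.

For $p\ge1$, put
$$F_t(x_2,\dots,x_p)=\int\psi(y^{-1})\,Z_{g,p,t}(y,x_2,\dots,x_p)\,dy.$$
Gluing an annulus to the first circle shows that $F_{t+s}=e^{as}F_t$. Gluing it to the $i$-th circle instead shows that $F_{t+s}$ is $T_s$ applied to $F_t$ in the variable $x_i$. Since the eigenspace is one-dimensional,
$$F_t=\kappa_{g,p}\,e^{at}\prod_{i\ge2}\psi(x_i)$$
for some constants $\kappa_{g,p}>0$.

We have $\kappa_{0,2}=1$. Capping a circle with a disc gives $\kappa_{g,p}=\kappa_{g,p+1}\kappa_{0,1}$. Gluing two circles together gives $\kappa_{g+1,p}=\kappa_{g,p+2}$. Hence $\kappa_{g,p}=e^{b(2-2g-p)}$, where $e^b=\kappa_{0,1}$.

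Define
$$\mathsf{HF}'_X=e^{-a|M|-b\chi(M)}\prod_{\text{boundary}}\psi(x_i)^{-1}\prod_{\text{marks}}m(x_l)^{-1}\;\mathsf{HF}_X .$$
This family satisfies A1, A2 and A4–A6. It satisfies A3 and A7 with $dx$ replaced by the probability $\sigma=m\,dx$. For A7 this is the formula just obtained for $F_t$.

**Step 2: $\sigma$ is Haar measure.** Define free circles for $\mathsf{HF}'$ by integrating against $\sigma$. Lemma 1 then holds, with the same proof, with $\sigma$ in place of Haar measure. By part (a), the free-boundary laws on the surfaces $S_n$ are consistent. By A4 they define an invariant field on $S$. Let $(H,\nu)$ be its random pair from Theorem B.

Take two disjoint circles in $S$ with connected complement. By Lemma 1(b), their holonomies have law $\sigma$ and independent classes. Joining the circles by an arc gives a filled graph with no bounded face. So for every real continuous central function $f$,
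$$\mathbb E\,\lambda_H(f)=\sigma(f),\qquad\mathbb E\,\lambda_H(f)^2=\sigma(f)^2 .$$
Thus, almost surely, $\lambda_H$ and $\sigma$ agree on all conjugation-invariant sets. Fix such an $H$.

The $\varepsilon$-ball about $1$ has $\sigma$-measure $O(\varepsilon^{\dim G})$, and its $\lambda_H$-measure has order $\varepsilon^{\dim H}$. So $H$ contains the identity component $G^0$. The union of the conjugates of $H$ is closed and has full $\sigma$-measure. Since $m>0$, this union is $G$. By Jordan's theorem, a finite group is not the union of the conjugates of a proper subgroup. Applied to $G/G^0$, this gives $H=G$.

Therefore $\sigma=dx$, that is, $\psi(x)\psi(x^{-1})=1$. So $\mathsf{HF}'$ is a regular non-degenerate Markovian holonomy field. By the Corollary to Theorem A, it is a Yang–Mills field. ∎

## References

[BGK] L. Bowen, R. Grigorchuk, R. Kravchenko, *Characteristic random subgroups of geometric groups and free abelian groups of infinite rank*, arXiv:1402.3705.

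[G] F. Gabriel, *Planar Markovian holonomy fields*, arXiv:1501.05077.

[H] G. A. Hunt, *Semi-groups of measures on Lie groups*, Trans. Amer. Math. Soc. 81 (1956), 264–293.

[KI] Y. Kawada, K. Itô, *On the probability distribution on a compact group I*, Proc. Phys.-Math. Soc. Japan 22 (1940), 977–998.

[L] T. Lévy, *Two-dimensional Markovian holonomy fields*, Astérisque 329 (2010); arXiv:0804.2230.

[LN] T. Lemoine, E. Nohra, *Universality of two-dimensional Markovian holonomy fields*, arXiv:2608.15923.

[LOST] J. Lewandowski, A. Okołów, H. Sahlmann, T. Thiemann, *Uniqueness of diffeomorphism invariant states on holonomy-flux algebras*, Comm. Math. Phys. 267 (2006), 703–733.

[M] J. Moser, *On the volume elements on a manifold*, Trans. Amer. Math. Soc. 120 (1965), 286–294.

[RS] I. Runkel, L. Szegedy, *Area-dependent quantum field theory with defects*, arXiv:1807.08196.
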